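# Unavoidable singularities of algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the rational Chow groups of a smooth complex projective variety need not be generated by local complete intersections, by derived cycles, or by subschemes with any given bound on their local Betti numbers. In codimension two we determine the exact bound needed in every dimension.

## Introduction

Let $X$ be a smooth connected projective variety over $\mathbf C$. For a closed subscheme $Z\subset X$ and a closed point $x\in X$, put
$$\beta_x(Z)=\sum_i\dim\operatorname{Tor}_i^{\mathcal O_{X,x}}(\mathcal O_{Z,x},\kappa(x)).$$
This is the total rank of a minimal free resolution of $\mathcal O_{Z,x}$. At a point of $Z$ we have for example:

1. If $Z$ is a local complete intersection (lci) of codimension $c$, then $\beta_x(Z)=2^c$, whatever the multiplicity.
2. If $Z$ is Cohen–Macaulay of codimension two, and its ideal has $m$ minimal generators at $x$, then $\beta_x(Z)=1+m+(m-1)=2m$.

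We say that $Z$ has codimension $c$ if its largest components do, and write $[Z]$ for the sum of those components with their multiplicities. Our main result determines how singular one must allow $Z$ to be in order to obtain all cycles of codimension two.

**Theorem 0.1.** *For integers $m,n\ge2$, the following conditions are equivalent.*

*(i) $n<m(m+1)$.*

*(ii) For every $X$ of dimension $n$, the space $\mathrm{CH}^2(X)_{\mathbf Q}$ is spanned by Cohen–Macaulay subvarieties whose ideals are locally generated by $m$ elements.*

*(iii) For every $X$ of dimension $n$, the algebraic part of $H^4(X,\mathbf Q)$ is spanned by closed subschemes $Z$ of codimension two with $\beta_x(Z)\le 2m$ for all $x$.*

The implication (i) ⇒ (ii) is Kleiman's construction by degeneracy loci [Kl1]. The new assertion is that the singularities of this construction cannot be improved, in any dimension, even modulo homological equivalence. For $n=m(m+1)$, the counterexample is the product of an abelian surface with one of its generalized Kummer varieties. The class that cannot be represented is that of the universal subscheme.

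Derived geometry offers a further supply of cycles. A closed immersion $i:Z\to X$ of derived schemes is *quasi-smooth* of virtual codimension $c$ if it is locally the derived zero locus of $c$ functions. Khan [Kh] considers the map from the free abelian group on these *derived cycles* to the graded pieces of the $\gamma$-filtration on K-theory. Under the isomorphism $\mathrm{Gr}^c_\gamma K_0(X)_{\mathbf Q}\simeq \mathrm{CH}^c(X)_{\mathbf Q}$, it sends $Z$ to
$$[Z]:=\mathrm{ch}_c(i_*\mathcal O_Z).$$
The case $m=2$ of the theorem shows that this map need not be rationally surjective.

**Corollary 0.2** (Complete intersections). *For an integer $n\ge2$, the following conditions are equivalent.*

*(i) $n\le5$.*

*(ii) For every $X$ of dimension $n$, the space $\mathrm{CH}^*(X)_{\mathbf Q}$ is spanned by lci subschemes.*

*(iii) For every $X$ of dimension $n$, the algebraic part of $H^*(X,\mathbf Q)$ is generated as a $\mathbf Q$-algebra by derived cycles.*

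This disproves Conjectures 2 and 3 of Maggesi and Vezzosi [MV], which ask for generation by lci cycles and by products of lci cycles, respectively.

In arbitrary codimension we show that, on a large Grassmannian, bounded singularities produce no classes beyond the obvious one.

**Theorem 0.3.** *Let $c\ge2$, $m\ge1$ and $M=(m+1)^2$. Let $G$ be the Grassmannian of rank $k$ quotients of $\mathbf C^{k+l}$, where $k,l>cM$, and let $h$ be its Plücker class. Suppose that $Z$ is one of the following:*

*(a) a closed subscheme of $G$ of codimension $c$, such that $\beta_x(Z)\le2m$ outside a closed subset of codimension $>cM$ in $G$;*

*(b) a quasi-smooth closed derived subscheme of $G$ of virtual codimension $c$, where $2^c\le 2m$.*

*Then $[Z]$ is a rational multiple of $h^c$.*

There is no hypothesis on the degree or the multiplicities of $Z$. The dimension of $\mathrm{CH}^c(G)_{\mathbf Q}$ is the number of partitions of $c$, so we obtain:

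**Corollary 0.4** (Bounded singularities). *For every $c\ge2$ and every $r$, there is a Grassmannian $G$ such that $\mathrm{CH}^c(G)_{\mathbf Q}$ is not spanned by the derived cycles together with the subschemes satisfying $\beta_x\le r$ everywhere.*

These questions go back to Borel and Haefliger [BH], who asked whether smooth subvarieties generate the algebraic classes. With integer coefficients, the answer is positive below the middle dimension [KV] and negative in general [HRT], already on sixfolds [BD]. It remains negative if lci subvarieties are allowed [Ben]. The obstructions in those works are congruences, which disappear over $\mathbf Q$.

With rational coefficients, Kleiman proved that smooth subvarieties generate the cycles of dimension $<n/2+1$ [Kl1, Thm. 5.8]. The general case is recorded as open in [Ben, Question 0.15] and [BV, Question 0.1], and our results imply in particular that its answer is negative. The closest earlier work is that of Benoist and Voisin [BV]. Assuming Hartshorne's conjecture on complete intersections, they obtained the conclusion of Theorem 0.3 for smooth subvarieties of codimension two. They also showed that the symplectic analogue of the question has a positive answer, so that an obstruction should be of a holomorphic nature.

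Our obstruction is obtained as follows. A bound on Betti numbers forces a Schur functor to annihilate $\mathcal O_Z$ in the derived category, because this can be checked on fibres. That yields identities between traces of global endomorphisms, which we apply to contractions of the Atiyah class with vector fields. The argument takes place entirely on the ambient variety and needs no Lefschetz theorem for $Z$.

The ingredients have precedents. Traces of powers of the Atiyah class were studied by Kapranov [Ka], and Ramadoss used them to exclude certain morphisms between Grassmannians [Ra]. The passage from Schur functors to trace identities is classical for matrices [Pr] and is used for motives in [DM]. For Schur-finiteness of complexes, see [Ma]. In Section 4 we also use Mumford's argument with holomorphic two-forms [Mu].

## 1. Schur functors

Let $F$ be a perfect complex on $X$. Tensor products and pullbacks are derived. We say that $F$ has *superrank at most $(p|q)$* at $x$ if the cohomology of $F\otimes\kappa(x)$ has total dimension at most $p$ in even degrees and at most $q$ in odd degrees. When no point is mentioned, we require this at all closed points.

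For a partition $\lambda$ of $d$, let $\chi_\lambda$ be the corresponding irreducible character of $\mathfrak S_d$, and let
$$e_\lambda=\frac{\chi_\lambda(1)}{d!}\sum_g\chi_\lambda(g)\,g\in\mathbf Q[\mathfrak S_d]$$
be its central idempotent. The group $\mathfrak S_d$ acts on $F^{\otimes d}$ with the Koszul sign rule.

**Lemma 1.1.** *Let $\lambda$ be the rectangle with $p+1$ rows of length $q+1$, and let $d=(p+1)(q+1)$. If $F$ has superrank at most $(p|q)$, then $e_\lambda$ acts by zero on $F^{\otimes d}$ in the derived category.*

*Proof.* Represent $F$ by a bounded complex of vector bundles. Then $e_\lambda F^{\otimes d}$ is again such a complex. The cohomology of its fibre at $x$ is $e_\lambda H^{\otimes d}$, where $H=H^*(F\otimes\kappa(x))$.

The Schur functor attached to $\lambda$ annihilates a super vector space of dimension $(p'|q')$ if and only if $\lambda_{p'+1}\ge q'+1$; see [BR] or [De, Cor. 1.9]. Thus all fibres of $e_\lambda F^{\otimes d}$ are acyclic, and so is the complex itself by Nakayama's lemma. ∎

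Since $F$ is dualizable, there is a trace $\operatorname{tr}:\operatorname{Ext}^*(F,F)\to H^*(X,\mathcal O_X)$. For homogeneous $\varphi_1,\dots,\varphi_d\in\operatorname{Ext}^*(F,F)$ and $g\in\mathfrak S_d$, we have the standard formula
$$\operatorname{tr}\big(g\circ(\varphi_1\otimes\cdots\otimes\varphi_d)\big)=\pm\prod_{(i_1\,\cdots\, i_t)}\operatorname{tr}(\varphi_{i_t}\cdots\varphi_{i_1}),\tag{1.2}$$
where the product is over the cycles of $g$, including its fixed points. For a single cycle this follows by cancelling evaluations against coevaluations. The general case follows by multiplicativity of the trace. The sign comes from permuting the shifts.

**Lemma 1.3.** *Suppose that $F$ has superrank at most $(p|q)$, and let $M=(p+1)(q+1)$. Let $\varphi_1,\dots,\varphi_M\in\operatorname{Ext}^*(F,F)$ be homogeneous elements with $\varphi_i\varphi_j=0$ for all $i,j$. Then $\prod_j\operatorname{tr}(\varphi_j)=0$.*

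*Proof.* By Lemma 1.1, the trace of $e_\lambda\circ(\varphi_1\otimes\cdots\otimes\varphi_M)$ is zero. By (1.2), only the identity permutation contributes to it. Its coefficient in $e_\lambda$ is $\chi_\lambda(1)^2/M!\ne0$. ∎

The exact bound in Theorem 0.1 requires a finer identity.

**Proposition 1.4.** *Suppose that $F$ has superrank at most $(m|m-1)$, and let $s=m(m+1)/2$. Let $a,b\in\operatorname{Ext}^1(F,F)$ satisfy*
$$a^2=b^2=ab+ba=0,\qquad\operatorname{tr}(a)=\operatorname{tr}(b)=0.$$
*Then $\operatorname{tr}(ab)^s=0$ in $H^{2s}(X,\mathcal O_X)$.*

*Proof.* Put $\Phi=a^{\otimes s}\otimes b^{\otimes s}$, and set $T(z)=\operatorname{tr}(z\circ\Phi)$ for $z\in\mathbf Q[\mathfrak S_{2s}]$. Every word in $a,b$ with a repeated letter is zero, and the words of length one have trace zero. By (1.2), a permutation $g$ therefore has $T(g)=0$ unless each of its cycles is a transposition joining $\{1,\dots,s\}$ to $\{s+1,\dots,2s\}$. These permutations are the distinct involutions
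$$g_\tau=\prod_{i=1}^s\big(\tau(i)\ \ s+i\big)=\tau g_1\tau^{-1},\qquad\tau\in\mathfrak S_s,$$
where $\mathfrak S_s$ acts on the first $s$ letters.

We have $T(g_1)=\pm\operatorname{tr}(ab)^s$. Since $a$ has odd degree, $\tau^{-1}\Phi\tau=\operatorname{sgn}(\tau)\Phi$, and hence $T(g_\tau)=\operatorname{sgn}(\tau)T(g_1)$. Setting $w=\sum_\tau\operatorname{sgn}(\tau)g_\tau$, we conclude that
$$T(z)=T(g_1)\cdot(\text{coefficient of the identity in }zw)$$
for every $z$.

Let $\lambda$ be the rectangle with $m+1$ rows of length $m$, which is a partition of $2s$. Take $z=e_\lambda w$. Then $T(z)=0$ by Lemma 1.1. Taking traces in the regular representation shows that the coefficient of the identity in $e_\lambda w^2$ is $\chi_\lambda(1)\chi_\lambda(w^2)/(2s)!$. It remains to prove that $\chi_\lambda(w^2)\ne0$.

The permutation $g_\tau g_{\tau'}$ preserves both halves of $\{1,\dots,2s\}$. It acts on them by $\tau\tau'^{-1}$ and $\tau^{-1}\tau'$, which have the same cycle type. The restriction of $\chi_\lambda$ to $\mathfrak S_s\times\mathfrak S_s$ is $\sum_{\mu,\nu} c^\lambda_{\mu\nu}\,\chi_\mu\boxtimes\chi_\nu$, where the $c^\lambda_{\mu\nu}\ge0$ are Littlewood–Richardson coefficients. Consequently
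$$\chi_\lambda(w^2)=s!\sum_{\mu,\nu}c^\lambda_{\mu\nu}\sum_{\rho\in\mathfrak S_s}\operatorname{sgn}(\rho)\chi_\mu(\rho)\chi_\nu(\rho)=(s!)^2\sum_{\mu}c^\lambda_{\mu\mu'},$$
where $\mu'$ is the transpose of $\mu$.

The staircase $\delta=(m,m-1,\dots,1)$ is a partition of $s$ with $\delta'=\delta$. Its complement in $\lambda$ is $\delta$ rotated by a half turn, so $c^\lambda_{\delta\delta}=1$. The last sum is thus positive. ∎

## 2. Vector fields

**Construction 2.1.** Let $u$ be a vector field on $X$. For an $\mathcal O_X$-module $N$, let $P_u(N)$ be the sheaf $N\oplus N$ with the module structure
$$f\cdot(t,t')=(ft,\;ft'+u(f)t).$$
The functor $P_u$ is exact, and there is a natural exact sequence $0\to N\to P_u(N)\to N\to0$. Applying it termwise to a complex $F$ gives a connecting morphism
$$a_u\in\operatorname{Ext}^1(F,F),$$
natural in the derived category. Up to a universal sign, $a_u$ is the contraction with $u$ of the Atiyah class $\mathrm{At}(F)\in\operatorname{Ext}^1(F,F\otimes\Omega^1_X)$.

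We identify $H^*(X,\mathbf C)$ with $\bigoplus H^q(X,\Omega_X^p)$. Contraction with $u$ is an odd derivation of this algebra, which we denote by $\iota_u:H^q(X,\Omega_X^p)\to H^q(X,\Omega_X^{p-1})$.

**Lemma 2.2.** *For every perfect complex $F$ and all vector fields $u,v$, we have $a_ua_v=-a_va_u$, and in particular $a_u^2=0$. Moreover, there are nonzero universal constants $\epsilon_j$ such that*
$$\operatorname{tr}(a_{u_1}\cdots a_{u_j})=\epsilon_j\,\iota_{u_1}\cdots\iota_{u_j}\mathrm{ch}_j(F)\in H^j(X,\mathcal O_X).$$

*Proof.* Shifting a short exact sequence of complexes changes the sign of its connecting morphism, so $a_u(F[1])=-a_u(F)[1]$. Naturality of $a_u$ with respect to $a_v:F\to F[1]$ gives the first assertion.

For the second, recall that $\mathrm{ch}_j(F)$ is a nonzero universal multiple of $\operatorname{tr}(\mathrm{At}(F)^j)\in H^j(X,\Omega^j_X)$; see [Il, Ch. V] or [HL, §10.1]. Up to a universal sign, the contraction of $\mathrm{At}(F)^j$ with $u_1\wedge\dots\wedge u_j$ is
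$$\sum_{g\in\mathfrak S_j}\operatorname{sgn}(g)\,a_{u_{g(1)}}\cdots a_{u_{g(j)}}=j!\,a_{u_1}\cdots a_{u_j}.\qquad∎$$

**Corollary 2.3.** *Suppose that $F$ has superrank at most $(p|q)$, and let $M=(p+1)(q+1)$. For all vector fields $u$ and $v_{j,t}$, where $1\le j\le M$ and $2\le t\le c$, we have*
$$\prod_{j=1}^M\iota_u\,\iota_{v_{j,2}}\cdots\iota_{v_{j,c}}\,\mathrm{ch}_c(F)=0\quad\text{in }H^{cM}(X,\mathcal O_X).$$

*Proof.* Apply Lemma 1.3 to $\varphi_j=a_ua_{v_{j,2}}\cdots a_{v_{j,c}}$. The product of any two of these contains $a_u$ twice, and so vanishes by Lemma 2.2. ∎

**Corollary 2.4.** *Let $Z\subset X$ be a closed subscheme of codimension two with $\beta_x(Z)\le2m$ for all $x$. Then for all vector fields $u,v$ we have*
$$\big(\iota_u\iota_v[Z]\big)^{m(m+1)/2}=0\quad\text{in }H^{m(m+1)}(X,\mathcal O_X).$$

*Proof.* Since $\mathcal O_Z$ has rank zero, its even and odd Betti numbers at a point have the same sum, which is at most $m$. At a point of $Z$, a minimal resolution of the ideal $I_Z$ is obtained from that of $\mathcal O_Z$ by deleting the initial term $\mathcal O_X$ and shifting. Away from $Z$, the ideal is invertible. Hence $I_Z$ has superrank at most $(m|m-1)$.

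We have $\mathrm{ch}_1(I_Z)=0$ and $\mathrm{ch}_2(I_Z)=-[Z]$. By Lemma 2.2, Proposition 1.4 applies to $F=I_Z$ with $a=a_u$ and $b=a_v$, and gives the assertion. ∎

## 3. Cycles of codimension two

We first record the singularities produced by Kleiman's construction.

**Lemma 3.1.** *If $\dim X<m(m+1)$, then $\mathrm{CH}^2(X)_{\mathbf Q}$ is spanned by normal Cohen–Macaulay subvarieties whose ideals are locally generated by $m$ elements.*

*Proof.* The Chern character is rationally surjective, and
$$\mathrm{ch}_2(V)=\tfrac12c_2(\det V\oplus\det V)-c_2(V).$$
Thus the classes $c_2(V)$ of vector bundles span. For $L$ ample, $c_2(V\otimes L^t)$ is a polynomial in $t$. By interpolation from large values of $t$, it suffices to treat a globally generated bundle $V$, of rank $e\ge2$ say.

Choose a general map $\mathcal O_X^{e-1}\to V$, and let $D_j$ be the locus where its kernel on fibres has dimension at least $j$. By [Kl2] and [Fu, §14.4], $D_j$ is empty or has pure codimension $j(j+1)$, the scheme $D_1$ is Cohen–Macaulay of class $c_2(V)$, and $D_1\setminus D_2$ is smooth. By Serre's criterion, $D_1$ is a disjoint union of normal varieties.

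Near a point of $D_j\setminus D_{j+1}$, row and column operations identify the ideal of $D_1$ with the ideal of the $j+1$ maximal minors of a $(j+1)\times j$ matrix. Our hypothesis makes $D_m$ empty, so $j+1\le m$. ∎

Next we show that, in this codimension, derived cycles span the same space as classical lci cycles.

**Lemma 3.2.** *Let $i:Z\to X$ be a quasi-smooth closed immersion of virtual codimension two. Then $[Z]\in\mathrm{CH}^2(X)_{\mathbf Q}$ is a linear combination of classes of lci subschemes of codimension two.*

*Proof.* Locally, $i_*\mathcal O_Z$ is the Koszul complex on two functions $f,g$. They generate the ideal $I$ of the classical truncation of $Z$.

Suppose first that $I=0$. The truncation is then $X$, and the conormal sheaf of $i$ restricts to a rank two bundle $N$ on $X$. The excess intersection formula [Kh, Thm. 0.1] gives
$$[i_*\mathcal O_Z]=1-[N]+[\Lambda^2N],$$
whence $[Z]=c_2(N)$. For $L$ ample and $t\gg0$, the class $c_2(N\otimes L^t)$ is represented by the smooth zero locus of a section. We conclude by interpolation.

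Suppose now that $I\ne0$. Since $X$ is locally factorial, $I=\mathcal O_X(-D)\cdot J$, where $D$ is an effective Cartier divisor and $J$ defines a subscheme $R$ of codimension at least two. Either may be empty. Locally, $f=df'$ and $g=dg'$, where $d$ is an equation of $D$ and $f',g'$ are coprime generators of $J$. In particular $R$ is lci of codimension two, or empty.

The second homology of the Koszul complex is zero. Its cycles in degree one are freely generated by $(g',-f')$, and its boundaries by $d\cdot(g',-f')$. Its first homology is therefore a line bundle $\mathcal M$ on $D$. Its zeroth homology is an extension of $\mathcal O_D$ by $\mathcal O_R(-D)$. Thus
$$[i_*\mathcal O_Z]=[\mathcal O_R(-D)]+[\mathcal O_D]-[\mathcal M].$$
As $D$ is projective, we can write $\mathcal M\simeq\mathcal O_D(R_1-R_2)$ with effective Cartier divisors $R_1,R_2$ on $D$. These are lci in $X$, and $[\mathcal O_D]-[\mathcal M]=[\mathcal O_{R_2}]-[\mathcal M|_{R_1}]$. Applying $\mathrm{ch}_2$ gives $[Z]=[R]+[R_2]-[R_1]$. ∎

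## 4. Kummer varieties

Fix $m\ge2$ and put $s=m(m+1)/2$. Let $S$ be an abelian surface with a nonzero holomorphic two-form $\sigma$. Let $K$ be the generalized Kummer variety, which parametrizes subschemes of $S$ of length $s$ and sum zero.

By [Bea, §7], $K$ is a simply connected smooth projective variety of dimension $2s-2$, and $H^0(K,\Omega^2_K)$ is spanned by a symplectic form $\omega$. On the dense open set of reduced subschemes $\{x_1,\dots,x_s\}$, this form is $\sum_ix_i^*\sigma$.

For $n\ge2s$, set
$$Y=K\times\mathbf P^{n-2s},\qquad X=S\times Y,$$
and let $\pi:X\to Y$ be the projection. Then $\dim X=n$. Let $\Xi\subset X$ be the pullback of the universal subscheme of $S\times K$. It is finite and flat over $Y$, so it has codimension two.

We omit pullbacks along projections from the notation. We have $H^{0,1}(Y)=0$ and $H^{0,2}(Y)=\mathbf C\bar\omega$, with $\bar\omega^{s-1}\ne0$ and $\bar\omega^s=0$. By the Künneth formula, every $\alpha\in H^{2,2}(X)$ can be written uniquely as
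$$\alpha=\sigma\wedge\big(A(\alpha)\,\bar\sigma+B(\alpha)\,\bar\omega\big)+\alpha',$$
where $A(\alpha),B(\alpha)\in\mathbf C$ and the components of $\alpha'$ have holomorphic degree at most one along $S$. Normalizing $\sigma$ so that $\int_S\sigma\wedge\bar\sigma=1$, we have
$$\pi_*\alpha=A(\alpha),\qquad\pi_*(\alpha\wedge\bar\sigma)=B(\alpha)\,\bar\omega.\tag{4.1}$$

**Proposition 4.2.** *Every closed subscheme $Z\subset X$ of codimension two with $\beta_x(Z)\le2m$ for all $x$ satisfies $B([Z])=0$. On the other hand, $B([\Xi])=1$.*

*Proof.* We use twice the following observation. For a dense Zariski open $U\subset Y$, the kernel of $H^2(Y,\mathbf C)\to H^2(U,\mathbf C)$ is spanned by divisor classes, which have type $(1,1)$. Hence $\bar\omega$ has nonzero restriction to $U$.

Choose translation-invariant vector fields $u,v$ on $S$ with $\iota_u\iota_v\sigma=1$, and regard them as vector fields on $X$. Write $A=A([Z])$ and $B=B([Z])$. Then $\iota_u\iota_v[Z]=A\bar\sigma+B\bar\omega$, and Corollary 2.4 gives
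$$0=(A\bar\sigma+B\bar\omega)^s=sAB^{s-1}\,\bar\sigma\wedge\bar\omega^{s-1}.$$
Therefore $A=0$ or $B=0$.

Suppose that $A=0$. By (4.1), $A$ is the degree over $Y$ of the effective cycle $[Z]$, so no component of this cycle dominates $Y$. Thus $[Z]$ restricts to zero on $S\times U$ for some dense open $U\subset Y$. By (4.1) again, $B\bar\omega$ restricts to zero on $U$. Hence $B=0$ in this case too.

Finally, let $U\subset Y$ be the locus of reduced subschemes. Over $U$, the map $\Xi\to Y$ is a finite étale cover. The restriction of $\pi_*([\Xi]\wedge\bar\sigma)$ to $U$ is therefore represented by $\sum_ix_i^*\bar\sigma=\bar\omega$. It follows that $B([\Xi])=1$. ∎

## 5. Grassmannians

**Proposition 5.1.** *Let $c\ge2$ and $M=(p+1)(q+1)$. Let $G$ be the Grassmannian of rank $k$ quotients of $\mathbf C^{k+l}$, with $k>M$ and $l\ge cM$. Let $F$ be a perfect complex on $G$ which has superrank at most $(p|q)$ outside a closed subset $\Sigma$ of codimension $>cM$. Then $\mathrm{ch}_c(F)\in\mathbf Q\,h^c$.*

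*Proof.* Write $\mathrm{ch}_c(F)=P(x_1,\dots,x_k)$, where the $x_i$ are the Chern roots of the universal quotient bundle and $P$ is a homogeneous symmetric polynomial of degree $c$ with rational coefficients. We first show that the partial derivatives $\partial_1P,\dots,\partial_MP$ are linearly dependent.

Let $E$ be an elliptic curve with complex multiplication, and put $X=E^{cM}$. Its Néron–Severi group has rank $(cM)^2$, so it spans
$$H^{1,1}(X)=\operatorname{Hom}\big(H^0(X,T_X),\,H^1(X,\mathcal O_X)\big)$$
over $\mathbf C$. The very ample classes contain the triples of all lattice points of the open ample cone. They are thus Zariski dense in $H^{1,1}(X)$.

Let $L_1,\dots,L_k$ be very ample line bundles on $X$, with classes $\ell_1,\dots,\ell_k$. Since $l\ge\dim X$, their direct sum is generated by $k+l$ sections, which define a morphism $f:X\to G$. Since $\dim X<\operatorname{codim}\Sigma$, we may compose with a general element of $\mathrm{GL}_{k+l}$ to arrange that $f(X)$ misses $\Sigma$. Then $f^*F$ has superrank at most $(p|q)$ everywhere, and Corollary 2.3 gives
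$$\prod_{j=1}^M\iota_u\,\iota_{v_{j,2}}\cdots\iota_{v_{j,c}}\,P(\ell_1,\dots,\ell_k)=0\tag{5.2}$$
for all vector fields $u,v_{j,t}$ on $X$. This identity is polynomial in the $\ell_i$. By density, it holds for arbitrary $\ell_1,\dots,\ell_k\in H^{1,1}(X)$.

Choose the $1+(c-1)M$ vector fields $u,v_{j,t}$ to be linearly independent. Choose a basis of the $cM$-dimensional space $H^1(X,\mathcal O_X)$, labelled $\xi_1,\dots,\xi_M$ and $\eta_{j,t}$, where $1\le j\le M$ and $2\le t\le c$. Put $\xi_i=0$ for $i>M$. Given any vectors $y_1,\dots,y_M\in\mathbf C^k$, we can choose the $\ell_i$ so that
$$\iota_u\ell_i=\xi_i,\qquad\iota_{v_{j,t}}\ell_i=(y_j)_i\,\eta_{j,t}.$$

The contractions are derivations which annihilate $H^1(X,\mathcal O_X)$. Since $\partial_iP$ is homogeneous of degree $c-1$, the chain rule shows that the $j$-th factor of (5.2) is
$$\pm(c-1)!\,\Big(\sum_{i=1}^M(\partial_iP)(y_j)\,\xi_i\Big)\,\eta_{j,2}\cdots\eta_{j,c}.$$
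Now $H^*(X,\mathcal O_X)$ is the exterior algebra on our basis. Hence (5.2) says that
$$\det\big((\partial_iP)(y_j)\big)_{1\le i,j\le M}=0.$$
As the $y_j$ are arbitrary, $\partial_1P,\dots,\partial_MP$ are linearly dependent.

Consider the $\mathfrak S_k$-stable subspace
$$W=\Big\{w\in\mathbf C^k:\sum_iw_i\,\partial_iP=0\Big\}.$$
Since $k>M$, it contains a vector $w$ with $w_k=0$ and some $w_i\ne0$. Subtracting the image of $w$ under the transposition $(i\ k)$ shows that $W$ contains the difference of the $i$-th and $k$-th standard basis vectors. By symmetry, all the $\partial_iP$ are equal. Thus $P$ is a multiple of $(x_1+\dots+x_k)^c=h^c$. ∎

## 6. Proofs

*Proof of Theorem 0.1.* Lemma 3.1 shows that (i) implies (ii). A Cohen–Macaulay subvariety as in (ii) has $\beta_x\le2m$ everywhere, so (ii) implies (iii).

If $n\ge m(m+1)$, take the $n$-dimensional variety $X$ of Section 4. By Proposition 4.2, the linear form $B$ vanishes on all the classes allowed in (iii), but not on the algebraic class $[\Xi]$. Hence (iii) fails. ∎

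*Proof of Corollary 0.2.* If $n\le5$, every cycle of codimension at least two has dimension $<n/2+1$, so it is rationally equivalent to a rational combination of smooth subvarieties by [Kl1, Thm. 5.8]. Subvarieties of codimension at most one are lci. Thus (i) implies (ii). Since lci subschemes are quasi-smooth, (ii) implies (iii).

If $n\ge6$, take $X$ as in Section 4 with $m=2$. The codimension two part of the algebra generated by derived cycles is spanned by derived cycles of virtual codimension two and by products of two divisor classes. The former are combinations of lci classes by Lemma 3.2. So are the latter, as one sees by writing each divisor as a difference of very ample ones. By Proposition 4.2, $B$ vanishes on all these classes, so $[\Xi]$ does not lie in the algebra. ∎

*Proof of Theorem 0.3.* Let $F$ be the direct image of $\mathcal O_Z$ on $G$, so that $\mathrm{ch}_c(F)=[Z]$. Every fibre of $F$ has Euler characteristic zero. In case (a), the total dimension of its cohomology is at most $2m$ outside a closed subset of codimension $>cM$. In case (b), $F$ is locally a Koszul complex on $c$ functions, so this dimension is at most $2^c\le2m$ everywhere. In both cases Proposition 5.1 applies with $p=q=m$. ∎
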